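\documentclass[11pt,a4paper]{amsart}

\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=3cm,bottom=3cm]{geometry}
\usepackage[hidelinks]{hyperref}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\BB}{\mathfrak B}
\newcommand{\IC}{\mathbb C}
\newcommand{\IR}{\mathbb R}
\newcommand{\ri}{\mathrm i}
\newcommand{\op}{\mathrm{op}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}

\numberwithin{equation}{section}
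\theoremstyle{plain}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{example}[proposition]{Example}

\title[Unique Free Factorization]{Unique Free Factorization for Free Products of Injective Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a free product of at least three injective factors with respect to ergodic states has no free product decompositions besides the evident ones. In particular, it remembers its free factors, their number and their states.
\end{abstract}

\maketitle

\section*{Introduction}

A free product $M_1\ast M_2$ of von Neumann algebras carries a closable derivation into the coarse bimodule that is inner on $M_1$ and zero on $M_2$. Peterson \cite{Pet09} used the associated semigroup to recover the free factors of certain tracial free products from the ambient algebra, following the Kurosh-type theorems of Ozawa \cite{Oza06} and of Ioana, Peterson and Popa \cite{IPP08}. Houdayer and Ueda \cite{HU16} proved a theorem of this kind for factors of arbitrary type. Wirth \cite{Wir24} showed that closable symmetric derivations generate semigroups of completely positive maps without a trace as well, and proposed non-tracial free probability and the rigidity theory of type III algebras as fields of application. Kumar and Wirth \cite{KW26} have since obtained fullness, primeness and solidity results along these lines.

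All of these theorems are driven by non-amenability. For amenable free factors the known results point the other way. The free product of $n$ copies of the hyperfinite II$_1$ factor is $L(\mathbb F_n)$ \cite{Dyk93}, and according to the recent preprint \cite{OAI26} these factors are isomorphic for all $n\geq 2$. Many free products of injective algebras with almost periodic states are free Araki--Woods factors, and then they only remember a subgroup of $\IR$ \cite{Hou07,HN21}. The closest positive result we know of is due to Houdayer, Shlyakhtenko and Vaes \cite{HSV19}. They recover free quasi-free states and certain free product states up to corners, provided that the centralizer is non-amenable.

We prove that free products of \emph{amenable} factors are as rigid as possible when the centralizers are \emph{trivial}.

\begin{theorem*}
Let $(N_j,\psi_j)_{j\in S}$ be a countable family of at least three non-trivial injective von Neumann algebras with separable preduals and ergodic states, and let $(N,\psi)$ be their free product. Let $(N,\phi)=\ast_{i\in I}(M_i,\phi_i)$ be any decomposition of $N$ as a free product of at least two non-trivial von Neumann algebras with faithful normal states. Then there are a unitary $v\in N$ and a partition $(S_i)_{i\in I}$ of $S$ such that
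\begin{equation*}
\psi=\phi(v\,\cdot\,v^\ast)\qquad\text{and}\qquad M_i=v\Big(\bigvee_{j\in S_i}N_j\Big)v^\ast\quad\text{for all }i\in I.
\end{equation*}
\end{theorem*}

A faithful normal state is \emph{ergodic} if its centralizer consists of the scalars. The hypothesis forces each $N_j$ to be the injective factor $R_\infty$ of type III$_1$, on which the ergodic states form a dense $G_\delta$ set \cite{MV24}. Nothing is assumed about the spectrum of the modular groups, and nothing about the competing algebras $M_i$ and states $\phi_i$.

As a consequence, for every ergodic state $\psi_0$ the free powers $(R_\infty,\psi_0)^{\ast n}$, $1\leq n\leq\infty$, are pairwise non-isomorphic. For $n\geq 3$ they determine $\psi_0$ up to an automorphism of $R_\infty$, and their outer automorphism group is the wreath product of $\Aut(R_\infty,\psi_0)$ with the symmetric group.

The obstacle to the usual approach is that the modular group of $\psi$ commutes with no non-amenable subalgebra, so that there is no spectral gap to make a deformation converge uniformly. We therefore do not use the semigroup generated by the derivation. We use the projection on $L^2(M_1\ast M_2)$ that implements the derivation, which can be applied to arbitrary elements without regard to domains.

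The strategy is easiest to describe for groups. Think of $L^2(M_1\ast M_2)$ as the edge space of the Bass--Serre tree and of the relative modular group $(\Delta_{\psi,\phi}^{\ri t})$ as a flow on this tree. Conjugating $\psi$ to $\phi$ amounts to finding a fixed edge. Each $N_j$ is amenable and therefore supplies a flow-invariant measure on the boundary. If no vertex is fixed, freeness makes these measures mutually singular. But an unbounded sequence of tree automorphisms has a subsequence that pushes everything except one point towards a single point, and so it cannot preserve three mutually singular measures. This is the convergence property in the sense of \cite{GM87}. Our main technical result, Theorem \ref{thm:two}, is a version of this statement for von Neumann algebras. In the absence of points it is derived from an asymptotic product rule.

Several ingredients come from earlier work. The elementary identity behind the product rule is a relative of the Cotlar identity for free Hilbert transforms of Mei and Ricard \cite{MR17}. Nuclear algebras of creation operators were applied to free products in \cite{Oza06}. Locating amenable subalgebras by means of central states is the method of Boutonnet and Carderi \cite{BC15}, and Lemmas \ref{lem:vertex} and \ref{lem:edge} adapt its free product version \cite{Oza15,BH18}; see also \cite{BH16} for modular invariant subalgebras. We use one result of \cite{HSV19}, quoted as Proposition \ref{prop:HSV}. In the continuous core, the $N_j$ give amenable algebras with a common diffuse subalgebra, so that our argument is related in spirit to the Peterson--Thom property \cite{Hay22}. It uses neither entropy nor random matrices.

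The method needs three free factors, since a translation of a tree does preserve two boundary points. The theorem distinguishes a free product of two injective algebras from all the free products $N$ above, but we do not know whether its conclusion holds for $\abs S=2$.

\subsection*{Outline of the article}

Section \ref{sec:basics} contains background on modular theory and free products and introduces stationary states, our substitute for invariant boundary measures. Section \ref{sec:product} establishes the product rule and deduces that at most two stationary states can be separated from each other. Section \ref{sec:separation} shows that free injective subalgebras produce separated states. Section \ref{sec:main} treats fixed vertices and fixed edges and proves the main result, Theorem \ref{thm:main}. Section \ref{sec:examples} collects examples.

\section{Basics}\label{sec:basics}

This section fixes notation and records the facts needed later. We refer to \cite{Tak03} for modular theory and to \cite{BO08} for nuclearity and injectivity. Inner products are linear in the second argument.

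\subsection{Modular theory}

Let $M$ be a von Neumann algebra with separable predual, in standard form on $H=L^2(M)$. Let $\phi$ be a faithful normal state with vector $\Omega$, modular operator $\Delta$ and modular conjugation $J$. For all $T\in B(H)$, not only for $T\in M$, we write
\begin{equation*}
\sigma_t(T)=\Delta^{\ri t}T\Delta^{-\ri t},\qquad \xi T=JT^\ast J\xi .
\end{equation*}
Let $\psi$ be a second faithful normal state, with vector $\psi^{1/2}$ in the positive cone, modular group $\sigma^\psi$ and centralizer $M_\psi$. Put
\begin{equation*}
u_t=[D\psi:D\phi]_t,\qquad U_t=u_t\Delta^{\ri t}.
\end{equation*}
Then $(U_t)$ is a strongly continuous unitary group that implements $\sigma^\psi$ on $M$, and
\begin{equation}\label{eq:cocycle}
U_tx\Omega=u_t\sigma_t(x)\Omega\quad(x\in M),\qquad u_t^\ast\psi^{1/2}=(\Delta^{\ri t}\psi^{1/2})u_t^\ast .
\end{equation}
We will use three elementary facts.
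\begin{itemize}
\item[(F1)] Each eigenspace of $(U_t)$ contains a dense set of vectors $x\Omega$ with $x\in M$. This follows by applying the mean ergodic theorem to the bounded averages $T^{-1}\int_0^Te^{-\ri\lambda t}u_t\sigma_t(y)\,dt$.
\item[(F2)] A positive compact operator that commutes with a one-parameter unitary group vanishes on the orthogonal complement of the eigenvectors of the group.
\item[(F3)] The support of the functional $\psi(x^\ast\,\cdot\,x)$ is the range projection of $x$. If a normal positive functional is invariant under a faithful normal conditional expectation onto a subalgebra, then its support lies in that subalgebra.
\end{itemize}

The state $\psi$ is \emph{ergodic} if $M_\psi=\IC 1$. In this case the multiples of $\psi^{1/2}$ are the only eigenvectors of $\Delta_\psi$. Indeed, if $x\neq0$ and $\sigma_t^\psi(x)=e^{\ri\lambda t}x$, then $x^\ast x$ and $xx^\ast$ are scalars and hence equal. Since $\psi(xx^\ast)=e^\lambda\psi(x^\ast x)$, we get $\lambda=0$ and $x\in\IC1$, and (F1) applies. A tensor product of one-parameter unitary groups has no eigenvectors as soon as one tensor factor has none. Hence free products of ergodic states are ergodic.

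Let $E$ be a $\phi$-preserving conditional expectation onto a von Neumann subalgebra $D$. We say that $(u_t)$ \emph{leaves} $D$ if there is a net $(t_\alpha)$ in $\IR$ such that
\begin{equation*}
E(x^\ast u_{t_\alpha}\sigma_{t_\alpha}(y))^\ast\to0\quad\text{strongly for all }x,y\in M.
\end{equation*}
Then $U_{t_\alpha}\to0$ weakly, so that $(U_t)$ has no eigenvectors.

\begin{proposition}[Houdayer--Shlyakhtenko--Vaes]\label{prop:HSV}
If $(u_t)$ does not leave $D$, then there are a faithful normal positive functional $\theta$ on $D$ and a non-zero partial isometry $v\in M$ with $v^\ast v\in M_\psi$ such that $vu_t=w_t\sigma_t(v)$ for all $t\in\IR$, where $w_t\in D$ is the Connes cocycle of $\theta$ with respect to $\phi|_D$.
\end{proposition}

This is contained in \cite[Theorem 3.1]{HSV19} and its proof, with $q=1$. The non-existence of the net is inequality (3.1) of that article, from which the conclusion is derived there.

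\subsection{Free products and their derivations}

From now on $(M,\phi)=(M_1,\phi_1)\ast(M_2,\phi_2)$ with $M_1,M_2\neq\IC1$. For $i\in\{1,2\}$ let $i'$ be the other index, let $M_i^\circ=\ker\phi_i$ and let $E_i$ be the $\phi$-preserving conditional expectation onto $M_i$. A \emph{reduced word} is a non-empty product of letters taken alternately from $M_1^\circ$ and $M_2^\circ$.

Let $P_i$ be the projection onto the closed span of the vectors $w\Omega$, where $w$ is a reduced word beginning in $M_i$, and let $F_i=1-P_i$. These projections commute with $\Delta^{\ri t}$, and $1-P_1-P_2$ is the projection onto $\IC\Omega$. We have $P_{i'}\leq F_i$ and
\begin{equation}\label{eq:F}
F_ixF_i=\phi(x)F_i\qquad(x\in M_i).
\end{equation}
By induction, every reduced word $w$ beginning in $M_i$ and ending in $M_k$ satisfies
\begin{equation}\label{eq:creation}
wF_k=P_iwF_k .
\end{equation}
These operator identities persist in every representation of $B(H)$. Right multiplication by a single letter can change the index of the first letter only for words of length at most one. Checking these cases gives
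\begin{equation}\label{eq:commutator}
P_i(\xi x)-(P_i\xi)x=\delta_{ik}\big(\ip{\Omega,\xi}\,\Omega x-\ip{\Omega,\xi x}\,\Omega\big)\qquad(x\in M_k,\ \xi\in H).
\end{equation}
The projections $JP_kJ$ record the index of the last letter and commute with $P_1$ and $P_2$. Conjugating \eqref{eq:commutator} by $J$ gives their commutators with left multiplication.

If $r\in M_i$ is a non-zero projection and $0\neq y\in M_{i'}^\circ$, then $E_i(ryr)=0$ and $\norm{ryr\Omega}=\phi(r)\norm{y\Omega}$ by freeness. Hence
\begin{equation}\label{eq:corner}
ryr\notin M_i .
\end{equation}

Let $\cA$ be the $\ast$-algebra generated by the entire analytic elements of $M_1$ and $M_2$. It is strongly dense in $M$, and $\cA\Omega=\Omega\cA$ is a Tomita algebra. For $\xi\in\cA\Omega$ let $\pi_l(\xi)$ be the element of $\cA$ with $\pi_l(\xi)\Omega=\xi$. Let $\cB$ be the $\ast$-algebra generated by $\cA$, $P_1$ and $P_2$. Both $\cB$ and $J\cB J$ leave $\cA\Omega$ invariant. Every $b\in\cB$ is entire analytic for $\sigma$, and we abbreviate $\hat b=\sigma_{-\ri/2}(b)\in\cB$. For $a\in\cA$, $b\in\cB$ and $\xi\in\cA\Omega$,
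\begin{equation}\label{eq:hat}
\pi_l(\xi a)=\pi_l(\xi)\hat a,\qquad \Delta^{1/2}b\xi=\hat b\Delta^{1/2}\xi .
\end{equation}

\begin{remark}
Define a derivation $\delta\colon\cA\Omega\to\cA\Omega\odot\cA\Omega$ by $\delta(\xi)=\ri(\xi\otimes\Omega-\Omega\otimes\xi)$ for $\xi\in M_1\Omega$ and $\delta(\xi)=0$ for $\xi\in M_2\Omega$. It is symmetric and closable in the sense of \cite{Wir24}, and its Dirichlet form is given by twice the number of letters from $M_1$. If $x\Omega\otimes y\Omega$ is read as the rank-one operator $\ip{y^\ast\Omega,\,\cdot\,}\,x\Omega$, then $\delta(x\Omega)=\ri[JP_1J,x]$ by \eqref{eq:commutator}. In this sense $\cB$ is obtained by adjoining to $\cA$ the mirror images of the projections that implement the derivations of the free product.
\end{remark}

\subsection{Stationary states}

A state $\Lambda$ on $B(H)$, not necessarily normal, is \emph{stationary} if $\Lambda|_M=\psi$ and $\Lambda\circ\Ad U_t=\Lambda$ for all $t\in\IR$. We write $\cH_\Lambda$ for its GNS space and $\omega$ for the cyclic vector, and we suppress the representation from the notation. The formulas
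\begin{equation*}
V(x\psi^{1/2})=x\omega\quad(x\in M),\qquad W_t(T\omega)=\sigma_t(T)u_t^\ast\omega\quad(T\in B(H))
\end{equation*}
define an isometry $V\colon H\to\cH_\Lambda$ and unitaries $W_t$ on $\cH_\Lambda$. They satisfy $Vx=xV$ for $x\in M$, $W_tTW_t^\ast=\sigma_t(T)$ for $T\in B(H)$, and $W_tVH=VH$.

\begin{lemma}\label{lem:existence}
Let $Q\subset M$ be an injective $\sigma^\psi$-invariant von Neumann subalgebra. There is a conditional expectation $\Psi\colon B(H)\to Q$ such that $\Lambda=\psi\circ\Psi$ is stationary. If $T\in B(H)$ and $T\omega=0$, then $TQ\omega=0$.
\end{lemma}
\begin{proof}
By injectivity, the $\psi$-preserving conditional expectation $E_Q\colon M\to Q$ extends to a unital completely positive map $\Psi_0\colon B(H)\to Q$. Let $\Psi$ be the average of the maps $\sigma^\psi_{-t}\circ\Psi_0\circ\Ad U_t$ with respect to an invariant mean on the discrete group $\IR$. It extends $E_Q$, so it is a conditional expectation, and $\psi\circ\Psi$ is stationary. If $T\omega=0$, then $\Psi(T^\ast T)=0$ because $\psi$ is faithful. Thus $\norm{Tx\omega}^2=\psi(x^\ast\Psi(T^\ast T)x)=0$ for $x\in Q$.
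\end{proof}

\section{A product rule at infinity}\label{sec:product}

The aim of this section is Theorem \ref{thm:two}, which holds for arbitrary $M_1$, $M_2$ and $\psi$. For $b\in\cB$ and $\xi\in\cA\Omega$ define
\begin{equation*}
C_b(\xi)=b\,\pi_l(\xi)-\pi_l(b\xi)\in\cB .
\end{equation*}
Then $C_a=0$ for $a\in\cA$, and
\begin{equation}\label{eq:leibniz}
C_{bb'}(\xi)=b\,C_{b'}(\xi)+C_b(b'\xi).
\end{equation}
For a stationary state, $C_b$ measures the failure of $V$ to commute with $b$:
\begin{equation}\label{eq:V}
(bV-Vb)\xi=C_b(\xi)V\Omega .
\end{equation}
We will show that $C_b$ satisfies a second product rule when $\xi$ is far away from $\Omega$.

Fix a sequence $(t_n)$ in $\IR$ and write $b_n=\sigma_{t_n}(b)$ for $b\in\cB$. Let $\cD$ be the linear span of the sequences $(\gamma_n\,a_n\Omega a')_n$ with $a,a'\in\cA$ and $(\gamma_n)$ a bounded scalar sequence. Define $\cD_0$ in the same way with $\gamma_n\to0$. A bounded sequence $(\xi_n)$ in $H$ is \emph{escaping} if $\ip{\eta_n,\xi_n}\to0$ for all $(\eta_n)\in\cD$.

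\begin{lemma}\label{lem:commute}
Let $b,c\in\cB$. The maps $(\xi_n)\mapsto(b_n\xi_n)$ and $(\xi_n)\mapsto(\xi_nc)$ preserve $\cD$, $\cD_0$ and the set of escaping sequences. If $(\xi_n)$ is escaping, then $\big(b_n(\xi_nc)-(b_n\xi_n)c\big)_n\in\cD_0$.
\end{lemma}
\begin{proof}
The spaces $\cD$ and $\cD_0$ are clearly preserved if $b,c\in\cA$. For $a'\in\cA$, repeated use of \eqref{eq:commutator} shows that $\xi\mapsto P_i(\xi a')-(P_i\xi)a'$ is a finite-rank operator with range in $\Omega\cA$. Moreover, $P_ia_n\Omega=\sigma_{t_n}(\pi_l(P_ia\Omega))\Omega$. Hence $P_i$ preserves $\cD$ and $\cD_0$. In the same way, $[JP_iJ,a]$ has finite rank and range in $\cA\Omega$. Since $[JP_iJ,a_n]=\sigma_{t_n}([JP_iJ,a])$ and $(\Omega a')P_i\in\Omega\cA$, the right action of $P_i$ preserves both spaces as well. The statement for escaping sequences follows by taking adjoints.

If $b$ and $c$ are single letters or projections $P_i$, the last claim is trivial or follows from \eqref{eq:commutator} and its conjugate by $J$. By the first part it passes to products in $b$ and in $c$.
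\end{proof}

\begin{lemma}\label{lem:product}
If $(\xi_n)$ is an escaping sequence in $\cA\Omega$ and $b,c\in\cB$, then
\begin{equation*}
\norm{C_{b_n}(\xi_nc)-C_{b_n}(\xi_n)\hat c}\to0 .
\end{equation*}
\end{lemma}
\begin{proof}
If $(\eta_n)\in\cD_0$, then $\norm{\pi_l(\eta_n)}\to0$ by \eqref{eq:hat}, and therefore $\norm{C_{b_n}(\eta_n)}\to0$ by Lemma \ref{lem:commute}.

First let $b=P_i$. For $c\in\cA$, equation \eqref{eq:hat} gives
\begin{equation*}
C_{P_i}(\xi_nc)-C_{P_i}(\xi_n)\hat c=\pi_l\big((P_i\xi_n)c-P_i(\xi_nc)\big),
\end{equation*}
which tends to zero in norm by Lemma \ref{lem:commute}. Next let $c=P_k=\hat c$. If $w\in\cA$ is a reduced word ending in $M_l$, then $C_{P_i}(w\Omega)F_l=0$ by \eqref{eq:creation}. Thus $C_{P_i}(w\Omega)P_k$ equals $C_{P_i}(w\Omega)$ if $l=k$ and vanishes if $l\neq k$. In both cases it equals $C_{P_i}((w\Omega)P_k)$. Together with $C_{P_i}(\Omega)=P_i$ this yields
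\begin{equation*}
C_{P_i}(\xi)P_k-C_{P_i}(\xi P_k)=\ip{\Omega,\xi}P_iP_k\qquad(\xi\in\cA\Omega),
\end{equation*}
which tends to zero along $(\xi_n)$. Since $c\mapsto\hat c$ is multiplicative and $(\xi_nc)$ is again escaping, the claim holds for $b=P_i$ and all $c\in\cB$.

It is trivial for $b\in\cA$. If it holds for $b$ and $b'$, then by \eqref{eq:leibniz} and Lemma \ref{lem:commute}, up to terms that tend to zero in norm,
\begin{equation*}
C_{b_nb_n'}(\xi_nc)\approx b_nC_{b_n'}(\xi_nc)+C_{b_n}((b_n'\xi_n)c)\approx\big(b_nC_{b_n'}(\xi_n)+C_{b_n}(b_n'\xi_n)\big)\hat c=C_{b_nb_n'}(\xi_n)\hat c .\qedhere
\end{equation*}
\end{proof}

Let $\Lambda_1,\dots,\Lambda_m$ be stationary states with isometries $V_1,\dots,V_m$. We call them \emph{separated} if there are sequences $(d_{j,l})_l$ of positive operators in $\cB$ such that $\sum_jd_{j,l}\leq1$ for all $l$ and
\begin{equation*}
\lim_{l\to\infty}d_{j,l}\eta=\eta\qquad(\eta\in V_jH,\ 1\leq j\leq m).
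\end{equation*}\begin{theorem}\label{thm:two}
If $(U_t)$ has no eigenvectors, then there are no three separated stationary states.
\end{theorem}
\begin{proof}
By Wiener's lemma and separability, we can choose $(t_n)$ such that $U_{t_n}\to0$ weakly. For every $\eta\in H$ the sequence $(u_{t_n}^\ast\eta)$ is escaping, because
\begin{equation*}
\ip{a_n\Omega a',u_{t_n}^\ast\eta}=\ip{U_{t_n}a\Omega,\eta a'^\ast}\to0\qquad(a,a'\in\cA).
\end{equation*}
Put $\zeta_n=u_{t_n}^\ast\psi^{1/2}$ and
\begin{equation*}
\Phi_n(b,c)=\ip{\zeta_n,b_n(\zeta_nc)}\qquad(b,c\in\cB).
\end{equation*}
Fix $\epsilon=1/25$ and $h\in M$ with $\norm{h\Omega-\psi^{1/2}}\leq\epsilon$.

\emph{Step 1.} We claim that for every stationary state $\Lambda$ and all contractions $b,c\in\cB$,
\begin{equation}\label{eq:estimate}
\limsup_n\abs{\Phi_n(b,c)}\leq\norm{b^\ast\omega}+6\epsilon+\norm h^2(1+\norm{\hat b})\norm{\hat c\,V\Omega}.
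\end{equation}
Let $X_n=b_nV-Vb_n$, so that $\norm{X_n}\leq2$ and
\begin{equation*}
\Phi_n(b,c)=\ip{b_n^\ast V\zeta_n,V(\zeta_nc)}-\ip{V\zeta_n,X_n(\zeta_nc)}.
\end{equation*}
Since $b_n^\ast V\zeta_n=W_{t_n}b^\ast\omega$, the first term has modulus at most $\norm{b^\ast\omega}$.

In the second term we approximate $\zeta_n$ in two different ways. By Kaplansky's density theorem there are $x_n\in\cA$ such that $\norm{x_n}\leq\norm h$ and the vectors $\xi_n=x_n\Omega$ satisfy $\norm{\xi_n-u_{t_n}^\ast h\Omega}\to0$. The sequence $(\xi_n)$ is escaping, and $\limsup_n\norm{\xi_n-\zeta_n}\leq\epsilon$. On the other hand, put $y_n=\sigma_{t_n}(h^\ast)u_{t_n}^\ast$. From $\norm{\Omega h^\ast-\psi^{1/2}}\leq\epsilon$ and \eqref{eq:cocycle} we get $\norm{\Omega y_n-\zeta_n}\leq\epsilon$. Up to an error of at most $6\epsilon+o(1)$, the second term therefore equals
\begin{equation*}
\ip{V(\Omega y_n),X_n(\xi_nc)}=\ip{V(\Omega y_n),C_{b_n}(\xi_nc)V\Omega}=\ip{C_{b_n}(\xi_n)^\ast V(\Omega y_n),\hat c\,V\Omega}+o(1),
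\end{equation*}
where we used \eqref{eq:V} and Lemma \ref{lem:product}. Now
\begin{equation*}
C_{b_n}(\xi_n)^\ast V(\Omega y_n)=x_n^\ast b_n^\ast V(\Omega y_n)-V\big((\pi_l(b_n\xi_n)^\ast\Omega)y_n\big),
\end{equation*}
and by \eqref{eq:hat},
\begin{equation*}
\norm{\pi_l(b_n\xi_n)^\ast\Omega}=\norm{\Delta^{1/2}b_n\xi_n}\leq\norm{\hat b}\norm{\Delta^{1/2}\xi_n}=\norm{\hat b}\norm{x_n^\ast\Omega}.
\end{equation*}
Hence $\norm{C_{b_n}(\xi_n)^\ast V(\Omega y_n)}\leq\norm h^2(1+\norm{\hat b})$, and \eqref{eq:estimate} follows.

\emph{Step 2.} Suppose that $\Lambda_1,\Lambda_2,\Lambda_3$ are separated by $(d_{j,l})$. For large $l$, the operators $b^{j}=d_{j,l}$ satisfy $\norm{(1-b^{j})\omega_j}\leq\epsilon$. We fix such $b^1,b^2,b^3$.

Let $d\gamma(s)=\pi^{-1/2}e^{-s^2}ds$. Shifting the contour of integration, we obtain
\begin{equation*}
\Big\lVert\int\sigma_{s-\ri/2}(1-d_{j,l})V_j\Omega\,d\gamma(s)\Big\rVert\leq e^{1/4}\int\norm{(1-d_{j,l})W_s^\ast V_j\Omega}\,d\gamma(s).
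\end{equation*}
As $W_s^\ast V_j\Omega\in V_jH$, the right side tends to zero for $l\to\infty$ by dominated convergence. Take $l$ large, approximate $\gamma$ by a finitely supported probability measure $\gamma'$, and put $c^{j}=\int\sigma_s(d_{j,l})\,d\gamma'(s)$. In this way we get positive operators $c^{j}\in\cB$ with $\sum_jc^{j}\leq1$ for which $\norm{\sigma_{-\ri/2}(1-c^{j})V_j\Omega}$ is as small as we like. By \eqref{eq:estimate}, applied to $\Lambda_j$, we can thus arrange that
\begin{equation}\label{eq:small}
\limsup_n\abs{\Phi_n(1-b^{j},1-c^{j})}\leq8\epsilon\qquad(j=1,2,3).
\end{equation}

If $d,c\in\cB$ and $c\geq0$, then Lemma \ref{lem:commute} gives
\begin{equation*}
\Phi_n(d^\ast d,c)=\ip{d_n\zeta_n,(d_n\zeta_n)c}+o(1),
\end{equation*}
and the inner product on the right is non-negative. Approximating $(b^{j})^{1/2}$ in norm by polynomials in $b^{j}$, we find $\liminf_n\operatorname{Re}\Phi_n(b^{j},c^{j})\geq0$. Moreover, $\sum_j\Phi_n(b^{j},1)\leq1$ and $\sum_j\Phi_n(1,c^{j})\leq1$. Therefore
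\begin{equation*}
\liminf_n\sum_{j=1}^3\operatorname{Re}\Phi_n(1-b^{j},1-c^{j})\geq3-1-1=1 .
\end{equation*}
This contradicts \eqref{eq:small}, since $24\epsilon<1$.
\end{proof}

\section{Separation of stationary states}\label{sec:separation}

We now show that the hypothesis of the main theorem produces three separated states, unless the flow fixes a vertex. Let $\BB$ be the $C^\ast$-algebra generated by $M_1$, $M_2$, $P_1$ and $P_2$. The first lemma says that its action on the ends of the tree is amenable, whatever the algebras $M_i$ are.

\begin{lemma}\label{lem:injective}
Assume that $(u_t)$ leaves both $M_1$ and $M_2$. Let $\Lambda_1,\dots,\Lambda_m$ be stationary states, and let $\cR$ be the von Neumann algebra generated by $\BB$ on $\cK=\bigoplus_j\overline{\BB\omega_j}$. Then $\cR$ is injective, and the image of $\cB$ is strongly dense in $\cR$.
\end{lemma}
\begin{proof}
Fix $i\in\{1,2\}$ and a stationary state $\Lambda$. Let $g$ be the projection of $\cH_\Lambda$ onto the subspace
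\begin{equation*}
\{\eta\in\cH_\Lambda\mid F_ix\eta=0\text{ for all }x\in M_i\}.
\end{equation*}
It commutes with $M_i$ and with all $W_t$, and $g\leq P_i\leq F_{i'}$. If $w$ is a reduced word beginning and ending in $M_{i'}$, then $wg=P_{i'}wg$ by \eqref{eq:creation}, so that $gwg=0$. Hence $gag=E_i(a)g$ for all $a\in\cA$.

For $a_1,\dots,a_n\in\cA$, the Cauchy--Schwarz inequality for the vectors $\omega$ and $\sum_ka_kga_k^\ast\omega$ gives
\begin{equation}\label{eq:bessel}
\Big(\sum_k\norm{ga_k^\ast\omega}^2\Big)^2\leq\sum_{k,l}\ip{E_i(a_k^\ast a_l)^\ast a_k^\ast\omega,\ ga_l^\ast\omega}.
\end{equation}
Only the normal action of $M$ on $VH$ occurs here. By Kaplansky's density theorem, \eqref{eq:bessel} therefore holds for all $a_k\in M$.

Let $a\in M$ be a contraction and take $a_k=u_{s_k}\sigma_{s_k}(a)$. Then $a_k^\ast\omega=W_{s_k}a^\ast\omega$, so that $\norm{ga_k^\ast\omega}=\norm{ga^\ast\omega}$. Since $(u_t)$ leaves $M_i$, we can choose $s_1,\dots,s_n$ successively such that the terms of \eqref{eq:bessel} with $k<l$ have modulus at most $1/n$. The terms with $k>l$ are their complex conjugates. We get $n^2\norm{ga^\ast\omega}^4\leq2n$ for every $n$, and hence $gM\omega=0$.

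Consider the closed span of the subspaces $w\ran g$, where $w=1$ or $w$ is a reduced word ending in $M_{i'}$. It is invariant under $M_1$ and $M_2$. By \eqref{eq:creation}, each of these subspaces lies in $\ran P_1$ or in $\ran P_2$. The closed span therefore reduces $\BB$. It is orthogonal to $\omega$, and consequently $g$ vanishes on $\overline{\BB\omega}$.

It follows that $M_iF_i\cK$ is total in $\cK$. By \eqref{eq:F}, the map $x\Omega\otimes\eta\mapsto x\eta$ extends to a unitary
\begin{equation*}
L^2(M_i)\otimes F_i\cK\to\cK,
\end{equation*}
under which $x\in M_i$ acts as $x\otimes1$. In particular, $M_i$ acts normally on $\cK$, so that $\cB$ has strongly dense image in $\cR$.

Choose a set $Y_i\subset M_i^\circ$ such that $Y_i\Omega$ is an orthonormal basis of $L^2(M_i)\ominus\IC\Omega$, and put $S_y=yF_i$ for $y\in Y_i$. These operators generate $B(L^2(M_i))\otimes1$, so the $S_y$ with $y\in Y_1\cup Y_2$ generate $\cR$. Since $(U_t)$ has no eigenvectors, stationary states vanish on the compact operators by (F2). Thus $P_1+P_2=1$ on $\cK$, and we have
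\begin{equation*}
S_y^\ast S_y=P_{i'}\quad(y\in Y_i),\qquad\sum_{y\in Y_i}S_yS_y^\ast=P_i
\end{equation*}
with strong convergence. So the $S_y$ form a Cuntz--Krieger family for a graph with two vertices. Graph $C^\ast$-algebras are nuclear \cite{Rae05}, and hence $\cR$ is injective.
\end{proof}

For the rest of this section, $(N,\psi)=\ast_{j\in S}(N_j,\psi_j)$ is a free product of non-trivial von Neumann algebras with ergodic states.

\begin{lemma}\label{lem:orthogonal}
Let $\cL$ be a normal Hilbert $N$-bimodule on which the representation of $N\odot N^\op$ is continuous for the minimal tensor norm. Let $1,2\in S$ be distinct indices, and let $\xi_1,\xi_2\in\cL$ be vectors such that $x\psi^{1/2}y\mapsto x\xi_jy$, for $x,y\in N_j$, defines an isometry from $L^2(N_j)$ to $\cL$. Then $\ip{\xi_1,a\xi_2b}=0$ for all $a,b\in N$.
\end{lemma}
\begin{proof}
By normality and linearity we may assume that $a=a_1wa_2$, where $a_j\in N_j$ and $w$ is $1$ or a reduced word that neither begins in $N_1$ nor ends in $N_2$. Since $N_j\xi_j\subset\overline{\xi_jN_j}$ and $b$ is arbitrary, we may further assume that $a=w$.

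Let $G_j\in B(L^2(N))$ be the projection onto the closed span of the vacuum and the words not beginning in $N_j$. Then
\begin{equation}\label{eq:split}
w=wG_2+G_1w(1-G_2).
\end{equation}
Choose $y_j,z_j\in N_j$ with $\psi(y_j)=0$ and $\ip{\psi^{1/2},y_j\psi^{1/2}z_j}=1$, and put
\begin{equation*}
Z_{j,n}=\frac1n\sum_{k=1}^n\sigma^\psi_k(y_j)\otimes\sigma_k^\psi(z_j)^\op .
\end{equation*}
These elements are bounded in the minimal norm. The unitary $\Delta_\psi^{\ri}$ has no eigenvectors orthogonal to $\psi^{1/2}$. By the mean ergodic theorem in $L^2(N_j)$ we get $Z_{j,n}\xi_j\to\xi_j$. By the analog of \eqref{eq:F} and Wiener's lemma,
\begin{equation*}
\norm{(G_j\otimes1)Z_{j,n}}_{\min}^2\leq\frac{\norm{z_j}^2}{n^2}\sum_{k,l=1}^n\abs{\psi(\sigma_k^\psi(y_j)\sigma_l^\psi(y_j)^\ast)}\to0 .
\end{equation*}
Now \eqref{eq:split} implies $\norm{Z_{1,n}^\ast(w\otimes b^\op)Z_{2,n}}_{\min}\to0$, and so
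\begin{equation*}
\ip{\xi_1,w\xi_2b}=\lim_n\ip{\xi_1,Z_{1,n}^\ast(w\otimes b^\op)Z_{2,n}\xi_2}=0.\qedhere
\end{equation*}
\end{proof}

\begin{proposition}\label{prop:vertex}
Assume that $N=M$, that the algebras $N_j$ are injective and that $\abs S\geq3$. Then $(u_t)$ does not leave both $M_1$ and $M_2$.
\end{proposition}
\begin{proof}
Suppose that it does. Fix three indices $1,2,3\in S$, apply Lemma \ref{lem:existence} to $N_j$ to get $\Psi_j$ and $\Lambda_j$, and define $\cK$ and $\cR$ as in Lemma \ref{lem:injective}. We show that $\Lambda_1,\Lambda_2,\Lambda_3$ are separated, in contradiction to Theorem \ref{thm:two}.

The subspace $\bigoplus_jV_jH$ of $\cK$ is invariant under $\cA$, which acts on it as a multiple of the standard representation. Restriction to this subspace maps the von Neumann algebra generated by $\cA$ on $\cK$ normally onto $M$. Let $\iota\colon M\to\cR$ be a normal, possibly non-unital, $\ast$-homomorphism that is a right inverse of this map. Then $\iota(x)V_j=V_jx$ for $x\in M$.

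Compression by the isometry $V_j|_{L^2(N_j)}$ agrees with $\Psi_j$ on $\BB$. It therefore defines a normal completely positive map $\tilde\Psi_j\colon\cR\to N_j$ with
\begin{equation*}
\tilde\Psi_j(\iota(x)T\iota(y))=x\tilde\Psi_j(T)y\qquad(x,y\in N_j,\ T\in\cR).
\end{equation*}
The support $s_j$ of $\tilde\Psi_j$ commutes with $\iota(N_j)$ and satisfies $s_j\leq\iota(1)$. It is also the support of the vector state $\psi\circ\tilde\Psi_j$ of $\omega_j$. On $s_j\cR s_j$, the map $T\mapsto\iota(\tilde\Psi_j(T))s_j$ is a conditional expectation onto a copy of $N_j$ that preserves this state. Let $\xi_j\in L^2(\cR)$ be the vector in the positive cone that represents $\psi\circ\tilde\Psi_j$. By Takesaki's theorem on conditional expectations, $x\psi^{1/2}y\mapsto\iota(x)\xi_j\iota(y)$ is isometric on $L^2(N_j)$.

Since $\cR$ is injective, it is semidiscrete, which means that the representation of $\cR\odot\cR^\op$ on $L^2(\cR)$ is continuous for the minimal norm. Hence Lemma \ref{lem:orthogonal} applies to $\cL=\iota(1)L^2(\cR)\iota(1)$. For $j\neq k$ and unitaries $a,b\in M$, it shows that $\iota(a)\xi_j\iota(a)^\ast$ and $\iota(b)\xi_k\iota(b)^\ast$ are orthogonal. Orthogonal vectors of the positive cone have orthogonal supports. Consequently the projections
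\begin{equation*}
r_j=\bigvee\{\iota(a)s_j\iota(a)^\ast\mid a\in M\text{ unitary}\}\in\cR
\end{equation*}
are mutually orthogonal. Moreover, $r_j$ is the identity on $V_jH$, since it fixes each of the vectors $a\omega_j$.

By Lemma \ref{lem:injective} and Kaplansky's density theorem, the column $(r_1,r_2,r_3)^T$ is a strong$^\ast$ limit of images of columns $(c_1,c_2,c_3)^T$ over $\cB$. These can be taken contractive as operators on $H$, because a surjective $\ast$-homomorphism of $C^\ast$-algebras maps the open unit ball onto the open unit ball. The spaces $V_jH$ are separable, so a sequence of triples $(c_j^\ast c_j)_j$ separates the three states.
\end{proof}

\section{Free product decompositions}\label{sec:main}

Two situations remain to be analyzed before the main theorem. If the flow fixes a vertex but no edge, then all invariant injective subalgebras lie in that vertex algebra. If it fixes an edge, then each of them lies in one of the two adjacent vertex algebras.

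\begin{lemma}\label{lem:vertex}
Assume that $(U_t)$ has no eigenvectors. Let $v\in M$ be an isometry with $vu_t=w_t\sigma_t(v)$ for all $t\in\IR$, where $w_t=[D\theta:D\phi_1]_t$ for a faithful normal positive functional $\theta$ on $M_1$. Then $vQv^\ast\subset M_1$ for every injective $\sigma^\psi$-invariant von Neumann subalgebra $Q\subset M$.
\end{lemma}
\begin{proof}
Let $\Lambda$ be as in Lemma \ref{lem:existence} and put $U_t'=w_t\Delta^{\ri t}$. Then $U_t'v=vU_t$, so the state $\Lambda(v^\ast\,\cdot\,v)$ is invariant under $\Ad U_t'$. By \eqref{eq:F}, the assignment $\ip{b\Omega,\,\cdot\,}\,a\Omega\mapsto aP_2b^\ast$, for $a,b\in M_1$, extends to a $\ast$-homomorphism on the compact operators of $L^2(M_1)$, and it is equivariant for $\Ad U_t'$. Hence there is a positive trace class operator $\rho$ on $L^2(M_1)$ that commutes with $(U_t')$ and satisfies
\begin{equation*}
\ip{a\Omega,\rho\,a\Omega}=\norm{P_2a^\ast v\omega}^2\qquad(a\in M_1).
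\end{equation*}
If $a\Omega$ is an eigenvector of $(U_t')$, then $v^\ast a\Omega$ lies in an eigenspace of $(U_t)$. So $v^\ast a=0$, and $\rho\,a\Omega=0$. By (F1) and (F2) we conclude that $\rho=0$. By Lemma \ref{lem:existence}, the set $vQ\omega$ is then contained in the $M_1$-invariant subspace
\begin{equation*}
\cK_0=\{\eta\in\cH_\Lambda\mid P_2a\eta=0\text{ for all }a\in M_1\}.
\end{equation*}

Let $w$ be a reduced word beginning and ending in $M_2$. Since $\cK_0\subset\ran F_2$, equation \eqref{eq:creation} gives $w\cK_0\subset\ran P_2$, which is orthogonal to $\cK_0$. The elements $awa'$ with $a,a'\in M_1$ span a weak$^\ast$ dense subspace of $\ker E_1$. For every $x\in Q$, the normal functional $\psi(x^\ast v^\ast\,\cdot\,vx)$ is therefore invariant under $E_1$. If $x$ is a projection, (F3) shows that $vxv^\ast\in M_1$.
\end{proof}

\begin{lemma}\label{lem:edge}
Assume that $\psi$ is ergodic and that $(U_t)$ has an eigenvector. Then there is an isometry $v\in M$ such that $p=vv^\ast\in M_\phi$ and $\psi=\phi(v\,\cdot\,v^\ast)/\phi(p)$, and such that the following holds. For every injective $\sigma^\psi$-invariant von Neumann subalgebra $Q\neq\IC1$ there is an index $i$ for which $vQv^\ast\subset M_i$ and $\phi_{i'}$ is ergodic.
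\end{lemma}
\begin{proof}
By (F1) there are $\lambda\in\IR$ and a non-zero $v\in M$ with $u_t\sigma_t(v^\ast)=e^{\ri\lambda t}v^\ast$. Then $v^\ast v\in M_\psi=\IC1$, so we may assume that $v$ is an isometry, and $p=vv^\ast\in M_\phi$. We have $vU_t=e^{\ri\lambda t}\Delta^{\ri t}v$, so $\Ad v$ conjugates $\sigma^\psi$ to the restriction of $\sigma$ to $pMp$. The normal functional $\phi(v\,\cdot\,v^\ast)$ is $\sigma^\psi$-invariant and hence, by ergodicity, a multiple of $\psi$.

\emph{Step 1: notation.} Let $D_i$ be the von Neumann algebra generated by the eigenoperators of $\sigma$ in $M_i$, and let $K_i\subset M_i$ be the kernel of the $\phi$-preserving conditional expectation onto $D_i$. It is a $\ast$-closed $D_i$-bimodule, and by (F1) the operator $\Delta$ has no eigenvectors in $\overline{K_i\Omega}$. Let $D=D_1\vee D_2$, with $\phi$-preserving conditional expectation $E_D$.

In this proof we only consider reduced words all of whose letters lie in one of the sets $D_1$, $D_2$, $K_1$, $K_2$. The \emph{degree} of such a word is the number of letters from $K_1\cup K_2$. This gives a decomposition $H=\bigoplus_{n\geq0}H_n$ into $D$-invariant subspaces, with $H_0=L^2(D)$. All eigenvectors of $\Delta$ lie in $H_0$, so $p\in D$. The algebra $pDp$ is the weak$^\ast$ closed span of its eigenoperators, and $\psi$ is ergodic. Hence
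\begin{equation}\label{eq:minimal}
pDp=\IC p .
\end{equation}

\emph{Step 2: the degree is at most one.} Let $\Lambda$ be the state of Lemma \ref{lem:existence} for $Q$, and put $\tilde Q=vQv^\ast$. If $d\in D$ is an eigenoperator, then the vector functional of $dv\omega$ on $B(H)$ is $\sigma$-invariant. As in the previous proof, $y\mapsto\norm{F_iy^\ast dv\omega}^2$ is the quadratic form of a positive trace class operator on $L^2(M_i)$ that commutes with $\Delta^{\ri t}$. By (F2) it vanishes for $y\in K_i$. By density and Lemma \ref{lem:existence}, the set $\tilde Qv\omega=vQ\omega$ is contained in the $D$-invariant subspace
\begin{equation*}
\cK_0=\{\eta\in\cH_\Lambda\mid F_iyd\eta=0\text{ for all }i\in\{1,2\},\ y\in K_i,\ d\in D\}.
\end{equation*}

Let $w=yw'y'$ be a reduced word with $y\in K_i$ and $y'\in K_k$, where $w'$ may be empty. Then $y'\cK_0\subset\ran P_k$, and by \eqref{eq:creation} we get $w'y'\cK_0\subset\ran F_i$. So $w\cK_0\subset y\ran F_i$, which is orthogonal to $\cK_0$. Hence
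\begin{equation}\label{eq:degree}
\phi(x^\ast d_1wd_2x')=0\qquad(x,x'\in\tilde Q,\ d_1,d_2\in D).
\end{equation}
Take $x'=p$ and use $p\in M_\phi$. Since every word of degree at least two has the form $d_1wd_2$, we obtain $\tilde Q\Omega\subset H_0\oplus H_1$.

\emph{Step 3: only one index occurs.} For $i\in\{1,2\}$ let
\begin{equation*}
X_i=\{E_D(yd_1x)\mid y\in K_i,\ d_1\in D,\ x\in\tilde Q\}\subset Dp .
\end{equation*}
We claim that for $g\in X_i$, $g'\in X_k$ and $d\in D$,
\begin{equation}\label{eq:X}
\phi(g^\ast dg')=0\qquad\text{if }i\neq k,\text{ or if }i=k\text{ and }E_i(d)=0.
\end{equation}
By normality and linearity we may assume that $d=aw'a'$, where $a\in D_i$, $a'\in D_k$, and $w'$ is a possibly empty word of degree zero such that $K_iw'K_k$ consists of reduced words. Let $L_i$ be the closed span of the words whose first letter lies in $K_i$. It is $D_i$-invariant, and $dL_k$ is orthogonal to $L_i$ and to $H_0$.

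Inspection of the first letter shows that $K_i(H_0\oplus H_1)\subset H_0\oplus L_i$. If $g=E_D(yd_1x)$ and $g'=E_D(y'd_2x')$, Step 2 therefore gives
\begin{equation*}
yd_1x\Omega\in g\Omega+L_i,\qquad y'd_2x'\Omega\in g'\Omega+L_k .
\end{equation*}
It follows that $\phi(g^\ast dg')=\phi(x^\ast d_1^\ast(y^\ast dy')d_2x')$, which vanishes by \eqref{eq:degree}. This proves \eqref{eq:X}.

By \eqref{eq:minimal} and $Q\neq\IC1$, the space $\tilde Q\Omega$ is not contained in $H_0$. So it is not orthogonal to $H_1$, and some $X_i$ contains an element $g\neq0$. By \eqref{eq:minimal}, $g^\ast g$ is a positive multiple of $p$. The same would be true for a non-zero $g'\in X_{i'}$, which contradicts \eqref{eq:X} with $d=gg'^\ast$. Thus $X_{i'}=\{0\}$, and
\begin{equation}\label{eq:location}
\tilde Q\Omega\subset H_0\oplus\overline{\operatorname{lin}}\,DK_iD\Omega .
\end{equation}
Finally, \eqref{eq:X} and (F3) show that the range projection $r$ of $g$ lies in $M_i$. It is equivalent to $p$ in $D$, so $rDr=\IC r\subset M_i$. By \eqref{eq:corner} this forces $D_{i'}=\IC1$. Hence $\phi_{i'}$ is ergodic, $D=D_i$, and \eqref{eq:location} becomes $\tilde Q\subset M_i$.
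\end{proof}

\begin{theorem}\label{thm:main}
Let $(N,\psi)=\ast_{j\in S}(N_j,\psi_j)$, where $S$ is countable, $\abs S\geq3$, and each $N_j\neq\IC1$ is an injective von Neumann algebra with separable predual and ergodic state $\psi_j$. Let $\phi$ be a faithful normal state on $N$ such that $(N,\phi)=\ast_{i\in I}(M_i,\phi_i)$, where $\abs I\geq2$ and $M_i\neq\IC1$. Then there are a unitary $v\in N$, unique up to a scalar, and a partition $(S_i)_{i\in I}$ of $S$ such that $\psi=\phi(v\,\cdot\,v^\ast)$ and
\begin{equation*}
M_i=v\Big(\bigvee_{j\in S_i}N_j\Big)v^\ast\qquad(i\in I).
\end{equation*}
\end{theorem}
\begin{proof}
Suppose first that $I=\{1,2\}$, and write $M=N$. The state $\psi$ is ergodic, and each $N_j$ is $\sigma^\psi$-invariant. If $v$ is an isometry, then the algebras $vN_jv^\ast$ cannot all lie in the same $M_i$. Otherwise $r=vv^\ast$ would be a projection in $M_i$ with $rMr\subset M_i$, contrary to \eqref{eq:corner}.

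By Proposition \ref{prop:vertex} we may assume that $(u_t)$ does not leave $M_1$. The partial isometry of Proposition \ref{prop:HSV} is an isometry, because $M_\psi=\IC1$. If $(U_t)$ had no eigenvectors, Lemma \ref{lem:vertex} would conjugate every $N_j$ into $M_1$ by this isometry, which we have just excluded. So $(U_t)$ has an eigenvector.

Let $v$ now be the isometry of Lemma \ref{lem:edge}. That lemma assigns an index $i$ to each $N_j$, and both indices occur. Hence $\phi_1$ and $\phi_2$ are ergodic, and so is $\phi$. Thus $vv^\ast=1$ and $\psi=\phi(v\,\cdot\,v^\ast)$.

Let $S_i=\{j\mid vN_jv^\ast\subset M_i\}$ and $\tilde M_i=\bigvee_{j\in S_i}vN_jv^\ast\subset M_i$. The algebras $\tilde M_1$ and $\tilde M_2$ generate $M$. By freeness, $E_i$ maps every word in $\tilde M_1$ and $\tilde M_2$ into $\tilde M_i$. Therefore $M_i=E_i(M)=\tilde M_i$.

For general $I$, apply this to the decomposition of $N$ into $M_i$ and the algebra generated by the remaining $M_k$. Two unitaries that conjugate $\phi$ to $\psi$ differ by an element of $N_\psi=\IC1$, so one unitary $v$ works for all $i$. The resulting sets $S_i$ are disjoint because $M_i\cap M_k=\IC1$ for $i\neq k$. They cover $S$ because the $M_i$ generate $N$, while no $N_j$ is contained in the algebra generated by the others.
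\end{proof}

\begin{corollary}\label{cor:iso}
Let $(N,\psi)$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item[(a)] Let $(M,\phi)=\ast_{i\in I}(M_i,\phi_i)$ be a free product of at least two non-trivial injective von Neumann algebras with arbitrary faithful normal states. Every isomorphism from $N$ onto $M$ is, up to an inner automorphism, the free product of state-preserving isomorphisms $(N_j,\psi_j)\to(M_{\alpha(j)},\phi_{\alpha(j)})$ for a bijection $\alpha\colon S\to I$.
\item[(b)] The group of $\psi$-preserving automorphisms of $N$ that permute the subalgebras $N_j$ maps isomorphically onto $\Out(N)$.
\end{enumerate}
\end{corollary}
\begin{proof}
A free product of two non-trivial algebras with ergodic states is not injective. This follows from Lemma \ref{lem:edge}, applied with $\psi=\phi$ and with $Q$ the whole algebra. So in (a) each set $S_i$ from Theorem \ref{thm:main} has exactly one element. The surjectivity in (b) is a special case of (a). If $\Ad v$ preserves $\psi$, then $v\in N_\psi=\IC1$, which gives injectivity.
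\end{proof}

\begin{remark}
The assumption $\abs S\geq3$ enters only through Proposition \ref{prop:vertex}. For $\abs S=2$ and $I=\{1,2\}$, the proof shows that the conclusion of Theorem \ref{thm:main} holds unless $(u_t)$ leaves both $M_1$ and $M_2$. In the language of trees, what remains to be excluded is a flow that translates along an axis, one end of which is fixed by $N_1$ and the other by $N_2$.
\end{remark}

\section{Examples}\label{sec:examples}

We close with three applications of Theorem \ref{thm:main}. The first concerns free powers, the second explicit states, and the third the failure of free absorption.

\begin{example}\label{ex:powers}
Let $\psi_0$ be an ergodic state on $R_\infty$, and let $N^{(n)}=(R_\infty,\psi_0)^{\ast n}$ for $1\leq n\leq\infty$. The factors $N^{(n)}$ are pairwise non-isomorphic. Indeed, $N^{(1)}$ is the only injective one, and of two distinct numbers $m,n\geq2$ at least one is at least three, so that Corollary \ref{cor:iso}(a) applies.

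For $n\geq3$ and any faithful normal state $\phi_0$ on $R_\infty$, the factor $(R_\infty,\phi_0)^{\ast n}$ is isomorphic to $N^{(n)}$ if and only if $\phi_0=\psi_0\circ\beta$ for an automorphism $\beta$ of $R_\infty$. Moreover,
\begin{equation*}
\Out(N^{(n)})\cong\Aut(R_\infty,\psi_0)^n\rtimes\operatorname{Sym}(n).
\end{equation*}
\end{example}

\begin{example}
Let $h$ be a self-adjoint operator without eigenvalues on a non-zero separable Hilbert space, and let $\psi_h$ be the gauge-invariant quasi-free state with covariance $(1+e^h)^{-1}$ on the CAR algebra. Its GNS von Neumann algebra is injective. The modular group is implemented by the antisymmetric second quantization of $e^{-\ri th}\oplus\overline{e^{-\ri th}}$, which has no eigenvectors orthogonal to the vacuum. So $\psi_h$ is ergodic, and Example \ref{ex:powers} applies.

Suppose that the spectral measure of $h$ is equivalent to Lebesgue measure on $\IR$. Then for every $n$ the modular group of the free product state on $N^{(n)}$ has Lebesgue spectrum of infinite multiplicity on the complement of the vacuum. Thus the modular operators of all the free powers are unitarily equivalent, although no two of these factors are isomorphic.
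\end{example}

\begin{example}
Let $N$ be as in Theorem \ref{thm:main}, with $S$ finite. Then $N$ is not isomorphic to a free product $N\ast P$ for any von Neumann algebra $P\neq\IC1$ and any choice of faithful normal states. Otherwise $N$ would be isomorphic to the free product of a proper subfamily of the $N_j$, which Corollary \ref{cor:iso} excludes. For arbitrary $S$, every free factor of $N$ is unitarily conjugate to the free product of a subfamily. In particular, no non-trivial finite von Neumann algebra is a free factor of $N$.
\end{example}

\end{document}
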